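\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[centering,margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{paralist}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prp}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Normal complexes can have quasi-polynomial diameter}
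\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct normal simplicial complexes on $n$ vertices whose facet-ridge graphs have diameter at least $n^{(\log n)^{1/3-o(1)}}$. The Kalai--Kleitman theorem bounds this diameter from above by $n^{\log n+1}$. Thus the worst case is quasi-polynomial, and what is left to determine is the power of the logarithm. The lower bound also holds for connected layer families, and for complexes satisfying Serre's condition $(S_r)$ with $r$ as large as $n^{1-\delta}$.
\end{abstract}

\section{Introduction}

The simplex method solves a linear program by walking along edges of the feasible polyhedron. No pivot rule can beat a shortest edge path, so one wants to know how long shortest paths can be. For polytopes, polarity turns this into a question on simplicial complexes: how large is the diameter of the facet-ridge graph of a simplicial $(d+1)$-polytope with $n$ vertices? Hirsch's bound $n-(d+1)$ was refuted by Klee and Walkup \cite{KW} in the unbounded setting, and by Santos \cite{San12} for polytopes. Their examples miss it by a constant factor only, and say nothing on the order of growth.

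The general upper bounds use very little geometry. They rest on the fact that the boundary of a polytope is \emph{normal}: it is pure, and all its links of positive dimension are connected. Larman's argument \cite{Lar} gives a bound that is linear in $n$ and exponential in $d$. The other classical bound is quasi-polynomial. (Throughout, $\log$ is to base $2$.)

\begin{theorem}[Kalai \& Kleitman \cite{KK}, cf.\ {\cite[Thm.\ 3.12]{San13}}]\label{thm:KK}
A normal $d$-complex with $n$ vertices has diameter at most $n^{\log(d+1)+1}$.
\end{theorem}

For refinements, see \cite{Todd, Suk, LGY, BM}. Much more is true under an extra hypothesis: Adiprasito and Benedetti \cite{AB} proved that normal \emph{flag} complexes satisfy the Hirsch bound itself. So normal complexes with no missing faces other than edges have linear diameter, and one is led to ask whether the others can really be so much worse.

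\begin{problem}[cf.\ \cite{EHRR, Polymath, San13}]\label{pb:main}
Does the largest diameter of a normal complex grow quasi-polynomially with the number of vertices, or is this type of growth an artifact of the proof of Theorem~\ref{thm:KK}?
\end{problem}

Eisenbrand, H\"ahnle, Razborov and Rothvo\ss{} \cite{EHRR} isolated the structure to which the two upper bounds apply, the \emph{connected layer families}, and constructed such families of length $\Omega(n^2/\log n)$. The Polymath~3 project \cite{Polymath} sought a polynomial upper bound for them, and H\"ahnle conjectured a quadratic one, see \cite[Sec.\ 3]{San13}. For normal complexes, the examples on record until very recently had linear diameter, cf.\ \cite[Sec.\ 1]{BM}. A disproof of the polynomial Hirsch conjecture has now been announced by OpenAI \cite{OAI}: there are polytopes whose diameter outgrows every fixed power of the number of facets. This is the closest earlier result. We know it only from the account in \cite[Sec.\ 1]{CW}, which states no rate of growth, and we do not use it.

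Here we answer Problem~\ref{pb:main}: quasi-polynomial growth does occur.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that for every large enough $n$, some normal complex $C$ with $n$ vertices has
\[
\diam(C)\ \ge\ 2^{\,c\,(\log n/\log\log n)^{4/3}}\ =\ n^{(\log n)^{1/3-o(1)}}.
\]
\end{theorem}

To our knowledge, this is the first lower bound of the form $n^{(\log n)^{\delta}}$, $\delta>0$, for normal complexes or for connected layer families. The proof has two parts: we build a device called a register (Section~\ref{sec:reg}), and then assemble many registers into a complex (Section~\ref{sec:sweep}).

The idea is as follows. If we sort the facets of a normal complex by their distance from a fixed one, we see a complex evolving in time. Each face lives during an interval, and each facet lives for a single step. We call such an evolution a \emph{sweep}. Every sweep can be turned back into a normal complex at polynomial cost, so our task is to find long sweeps on few vertices.

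The obvious way to lengthen a sweep is to replay it $m$ times. But a face seen in two replays must stay alive in between, so it must not reveal anything about the sweep being replayed. We therefore hide the vertices. A \emph{register} is a family of complexes whose faces either show a symbol or are blank, in such a way that anything left over from an earlier replay is blank. We write each vertex of the sweep as the sum of two symbols, and store these in two registers, one running forward in time and one backward. A face common to two replays is then blank in one of the two, and the sum cannot be read.

Registers are large, so this step alone does not pay off. Its merit is that the number of vertices one has to \emph{inspect}, in order to tell the time of a facet, grows far more slowly than the length. The second step shows that this is the number that matters:

\begin{quote}\em
If the time in a sweep of length $N$ can be read from a random set of $\omega$ vertices, then the length of a large sweep can be multiplied by $N$ while its number of vertices is multiplied by little more than $\omega$.
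\end{quote}

\noindent When we iterate this, the size of the registers is paid for only once.

Several tools are borrowed from computer science. Splitting a symbol into two summands is the simplest form of secret sharing, cf.\ \cite{Shamir}. Reading the time from a few random positions is modeled on locally decodable codes \cite{KT}. The register is organized by a binary counter, as in the logarithmic method of Bentley and Saxe \cite{BS}. Graphs of polynomials serve as sets with small intersections, as in \cite{NW}.

\subsection{Consequences}

Let $H(n)$ be the largest diameter of a normal complex with $n$ vertices. Theorems~\ref{thm:KK} and~\ref{thm:main} determine $\log\log H(n)$ up to a constant factor.

\begin{cor}
As $n\to\infty$, we have $(\log n)^{4/3-o(1)}\le\log H(n)\le(\log n)^{2}+\log n$.
\end{cor}

A \emph{connected layer family} \cite{EHRR} is a sequence of disjoint nonempty families of sets of equal size, such that for each set $\sigma$, the families with a member containing $\sigma$ are consecutive. The facets of a normal complex, sorted by their distance from a fixed facet, form one. Hence:

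\begin{cor}
There are connected layer families of length $n^{(\log n)^{1/3-o(1)}}$ on $n$ symbols.
\end{cor}

In particular, an argument that applies to all connected layer families cannot prove a diameter bound such as $n^{(\log\log n)^{O(1)}}$, or $n^{(\log n)^{\delta}}$ with $\delta<1/3$.

Normality is equivalent to Serre's condition $(S_2)$ for the Stanley--Reisner ring, cf.\ \cite{Holmes}. More generally, for $r\ge2$, a pure complex satisfies $(S_r)$ over a field if and only if each link $\Lambda$ has $\widetilde H_i(\Lambda)=0$ for all $i<\min\{r-1,\dim\Lambda\}$, see \cite{MT}. These stronger conditions do not help. The following is proved together with Theorem~\ref{thm:main}.

\begin{cor}\label{cor:serre}
Let $0<\delta<1$. If the constant $c$ is allowed to depend on $\delta$, then the complex in Theorem~\ref{thm:main} can be chosen to satisfy $(S_r)$, over every field, for $r=\lfloor n^{1-\delta}\rfloor$.
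\end{cor}

\begin{rem}
Our construction does not produce polytopes or spheres, so Theorem~\ref{thm:main} gives no lower bound for those classes. We also do not determine the correct power of the logarithm.
\end{rem}

\subsection{Set-up}

A \emph{complex} on a finite set $V$ is a nonempty family of subsets of $V$, its \emph{faces}, that is closed under taking subsets. We call the elements of $V$ \emph{points}; not all of them need be vertices. \emph{Facets} are maximal faces, and a complex is \emph{pure} of \emph{rank} $p$ if all its facets have $p$ elements. The \emph{link} $\Lk(\sigma,C)$ of a face $\sigma$, possibly empty, consists of the sets $\rho$ disjoint from $\sigma$ with $\rho\cup\sigma\in C$. We write $[m]=\{1,\dots,m\}$.

\begin{definition}[Diameter and normality]
Let $C$ be pure. Two facets are \emph{adjacent} if they differ in exactly one vertex, and $\diam(C)$ is the diameter of the resulting graph. The complex $C$ is \emph{normal} if all its links of dimension at least $1$ are connected. By induction on the dimension, this is equivalent to asking that the facets containing any given face induce a connected subgraph.
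\end{definition}

The next notion is the non-uniform version of a connected layer family, as considered in \cite{Polymath}.

\begin{definition}[Sweeps]
Let $K_1,\dots,K_L$, with $L\ge 2$, be complexes on $V$, called \emph{layers}. A set is \emph{private} if it is a face of exactly one layer. The sequence is a \emph{sweep} of \emph{length} $L$ if
\begin{compactitem}
\item[(S1)] $K_a\cap K_c\subseteq K_b$ whenever $a\le b\le c$, and
\item[(S2)] every facet of every layer is private.
\end{compactitem}
\end{definition}

The empty set is never private. A face of a layer that contains a private set is private itself.

\begin{definition}[Colors and probes]
If $V$ is partitioned into \emph{color classes}, a subset is \emph{rainbow} if it meets each class at most once. A sweep is \emph{$q$-colored} if all classes have size $q$ and all faces are rainbow. A \emph{probe} for a sweep is a random subset $W\subseteq V$ such that for each facet $X$ of each layer, $X\cap W$ is private with probability at least $1/2$. A probe for a colored sweep has \emph{width} $w$ if it is always a union of at most $w$ color classes.
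\end{definition}

\section{The register}\label{sec:reg}

\begin{definition}[Registers]
Let $m,q\ge2$. Let $U$ be a finite set, partitioned into color classes of size $4q$ that are grouped in pairs. The union of such a pair is a \emph{window}, and a two-element subset of a window is a \emph{twin}. An \emph{$(m,q)$-register} on $U$ consists of complexes $P_t$ and $P_{t,x}$ with rainbow faces, for $t\in[m]$ and $x\in\Z_q$, such that
\begin{compactitem}
\item[(R1)] $P_{t,x}\cap P_{t,y}=P_t$ whenever $x\ne y$;
\item[(R2)] $P_{a,x}\cap P_{c,y}\subseteq P_b$ whenever $a<b\le c$, for all $x$ and $y$;
\item[(R3)] each twin is a face of $P_{t,x}$ for at most one pair $(t,x)$;
\item[(R4)] each facet of $P_{t,x}$ contains a twin in at least half of the windows.
\end{compactitem}
\end{definition}

We think of the faces of $P_t$ as blank at time $t$, and of the other faces of $P_{t,x}$ as showing the symbol $x$. By (R1) and (R3), faces of $P_t$ contain no twins. So by (R4), no facet of $P_{t,x}$ lies in $P_t$.

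\begin{prp}\label{prp:reg}
Let $u\ge1$, and let $q\ge(200u)^{4u}$ be a power of two. Then there is a $(2^u,q)$-register on $(4q)^{2u+3}$ points.
\end{prp}

The set $U$ will be a vector space, and a face will show a symbol at time $t$ by filling a hyperplane whose direction depends on $t$. Sparse pieces of this hyperplane survive to later times. They are absorbed by allowances on cosets of subspaces, chosen so that each coset in use at time $t$ lies inside one of the hyperplanes of time $t$. Blankness can then be tested almost hyperplane by hyperplane, which is what (R1) requires.

We fix the constants
\[
m=2^u,\quad Q=4q,\quad M=32m^2,\quad \eps=\frac1{200u},\quad \beta_i=\frac{\eps^i}{Q},\quad \gamma=\frac{2m^2}{Q},\quad \tau=\frac{m\gamma}{Q},\quad \eta=\tau+\frac{M}{Q^2}.
\]
Then $\eta\le 18m^3/Q^2$, and the assumption on $q$ gives $Q\ge18m^4\eps^{-u-1}$. Therefore
\begin{equation}\label{eq:const}
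m\eta\le\beta_{u+1},\qquad \frac{\gamma}{Q}\le\eta\le\frac{\beta_u}{2},\qquad \frac MQ\le Q\eta\le\eps,\qquad \frac1Q\le\frac\gamma2 .
\end{equation}
In particular $M\le q$, so $M$ divides $q$.

\subsubsection*{Blocks and cells}

Identify the \emph{times} $1,\dots,m$ with the binary words of length $u$, in lexicographic order. A \emph{fork} is a binary word $v$ of length $|v|<u$; there are $m-1$ forks. The fork $v$ is \emph{ahead} of the time $t$ if $t$ precedes all times with prefix $v1$. In that case $v$ is ahead of all earlier times too, and there is a position in which $t$ has the digit $0$ and $v1$ has the digit $1$. For times $a<b$, let $a\wedge b$ be their longest common prefix. This fork is ahead of $a$, and $(a\wedge b)1$ is a prefix of $b$.

Let $\F$ be the field with $Q$ elements, and put
\[
U=U_0\oplus U_1\oplus\dots\oplus U_u,\qquad U_0=\F^3,\quad U_1=\dots=U_u=\F^2 .
\]
For a word $v$ of length at most $u$, let $H_v$ be the sum of those $U_i$ for which the $i$-th digit of $v$ is $1$. The cosets of $H_v$ are the \emph{$v$-cells}. Choose distinct elements $\theta_t\in\F$, one for each time. Let $\varphi_t$ be the linear form on $U$ with coefficients $(1,\theta_t,\theta_t^2)$ on $U_0$, with coefficients $(1,\theta_t)$ on $U_i$ if the $i$-th digit of $t$ is $0$, and vanishing on the remaining $U_i$. The $Q$ fibers of $\varphi_t$ are the \emph{$t$-blocks}, or blocks of time $t$.

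Let $\ell=(1,0,0)$ and $g=(0,1,0)$ in $U_0$. The color classes are the cosets of $\F\ell$. The windows are the cosets of $\F\ell+\{0,g\}$, which is a subgroup because $\F$ has characteristic $2$. We need four facts.

\begin{compactitem}
\item[(L1)] If $v$ is a prefix of $t$, possibly $t$ itself, then every $t$-block is a union of $v$-cells.
\item[(L2)] If $v$ is ahead of $t$, then $\varphi_t$ does not vanish on $H_{v1}$. If $v$ is also ahead of $a\ne t$, then $\varphi_a$ and $\varphi_t$ are linearly independent on $H_{v1}$.
\item[(L3)] Any two or three of the forms $\varphi_t$ are linearly independent.
\item[(L4)] Every block meets every color class in exactly one point. Every twin lies in at most one block.
\end{compactitem}

\noindent Fact (L1) holds since $\varphi_t$ vanishes on $H_t$. For (L2), take a position $i$ where $t$ has digit $0$ and $v1$ has digit $1$. On $U_i\subseteq H_{v1}$, the form $\varphi_t$ is $(1,\theta_t)$, while $\varphi_a$ is $0$ or $(1,\theta_a)$. Thus a linear relation on $H_{v1}$ cannot involve $\varphi_t$, and by symmetry it cannot involve $\varphi_a$. Fact (L3) follows from the Vandermonde determinant. Fact (L4) follows from $\varphi_t(\ell)=1$ and $\varphi_t(g+\lambda\ell)=\theta_t+\lambda$.

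Finally, label the $t$-blocks arbitrarily as $B_t(x,j)$, with $x\in\Z_q$ and $j\in\Z_4$. Split $\Z_q$ into $M$ parts of equal size. A \emph{$t$-sector} consists of all blocks $B_t(x,j)$ with $x$ in a given part.

\subsubsection*{Excess, marks and arrows}

For $Y,S\subseteq U$, let $\mu(Y\mid S)=|Y\cap S|/|S|$ be the \emph{density} of $Y$ in $S$, and let $\mu(Y)=\mu(Y\mid U)$. For a function $f$ on $U$, let $\E f$ be its mean, and let $\E_vf$ be the function obtained by averaging $f$ over each $v$-cell. The \emph{excess} $e_v(Y)$ of a set $Y$ is the function on $U$ defined recursively by
\[
e_\varnothing(Y)=\one_Y,\qquad e_{v0}(Y)=e_v(Y),\qquad e_{v1}(Y)=\max\{0,\ \E_{v1}e_v(Y)-\beta_{|v|+1}\}.
\]
It is monotone in $Y$. It is constant on each $v$-cell, and its value there depends only on the part of $Y$ in that cell. Induction on the length of the word $w$ gives
\begin{align}
e_w(Y\cup Z)&\le e_w(Y)+\E_w\one_Z, \label{eq:lip}\\
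e_w(Y)&\le\E_we_v(Y)\le e_w(Y)+\sum_{|v|<i\le|w|}\beta_i\qquad\text{if $v$ is a prefix of $w$.}\label{eq:prefix}
\end{align}

Let $\alpha$ be an $a$-block.
\begin{compactitem}[$\circ$]
\item If $v$ is a fork ahead of $a$ and $\Omega$ is a $v1$-cell, then $\alpha\cap\Omega$ is a \emph{$v$-spot} of $\alpha$. We say that $\alpha$ is \emph{marked at $v$} in $Y$ if $Y$ has density greater than $\gamma$ in some $v$-spot of $\alpha$. A block is never marked at a fork that is not ahead of its time.
\item If $\kappa$ is a $c$-block with $c>a$, then $\alpha\cap\kappa$ is a \emph{crossing}. We say that $Y$ has an \emph{arrow} $\alpha\to\kappa$ if $Y$ has density greater than $\gamma$ in this crossing.
\end{compactitem}
If $v$ is ahead of $a$ and $v1$ is a prefix of $c$, then by (L1) the crossing $\alpha\cap\kappa$ is a disjoint union of $v$-spots of $\alpha$. For every such $v$, and in particular for $v=a\wedge c$, we conclude:
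\begin{equation}\label{eq:arrow}
\text{if $\alpha\to\kappa$, then $\alpha$ is marked at $v$.}
\end{equation}

\subsection*{Construction of the register}

A set $Y\subseteq U$ is \emph{$t$-tame} if it satisfies the following conditions.
\begin{compactitem}
\item[(T1)] Every twin in $Y$ lies in a $t$-block.
\item[(T2)] For each fork $v$ ahead of $t$ and each time $a$, at most one $a$-block is marked at $v$; if $a>t$, none is.
\item[(T3)] For each fork $v$ ahead of $t$, every $Y'\subseteq Y$ in which no block is marked at $v$ has $e_{v1}(Y')=0$.
\item[(T4)] For all times $a<t$ and $c>a$, each $a$-block has an arrow to at most one $c$-block.
\item[(T5)] For each time $c>t$, all arrows that end in the same $c$-sector start at the same block.
\end{compactitem}

\smallskip\noindent A $t$-block $\kappa$ is \emph{quiet} in $Y$ if
\begin{compactitem}[$\circ$]
\item $Y\cap\kappa$ contains no twin, and $\kappa$ is not marked at any fork;
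\item at most one arrow ends at $\kappa$, and the mean of $e_t(Y)$ over $\kappa$ is at most $\tau+1/Q$.
\end{compactitem}
It is \emph{clean} if it is quiet, no arrow ends at it, and this mean is at most $\tau$. By (L1), both properties depend only on $Y\cap\kappa$. The set $Y$ is \emph{$t$-blank} if all $t$-blocks are quiet and each $t$-sector has at most one unclean block.

A block $B=B_t(x,j)$ is a \emph{carrier} of $Y$ if $Y\setminus B$ is $t$-blank, and every unclean block $B_t(y,i)\ne B$ in the sector of $B$ has $i=j-1$. This depends only on $Y\setminus B$. We define
\begin{align*}
P_t&=\{Y:\ Y\text{ is $t$-tame and $t$-blank}\},\\
P_{t,x}&=\{Y:\ Y\text{ is $t$-tame, and $B_t(x,j)$ is a carrier of $Y$ for some $j$}\}.
\end{align*}
All the conditions hold for the empty set and pass to subsets, so these are complexes. Their faces are rainbow by (T1) and (L4).

\subsection*{The construction is a register}

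\begin{lemma}\label{lem:tame}
Let $Y$ be $t$-tame.
\begin{compactenum}[\rm(a)]
\item Let $v$ be ahead of $t$. At most $m$ blocks are marked at $v$, and their times are at most $t$. If $D$ is their union, then $e_w(Y)\le\E_w\one_{Y\cap D}$ for every word $w$ with prefix $v1$.
\item Let $c>t$. At most $m$ arrows end at a $c$-block and start at a block of time other than $t$.
\end{compactenum}
\end{lemma}

\begin{proof}
(a) The first claim follows from (T2). No block is marked at $v$ in $Y\setminus D$, so $e_{v1}(Y\setminus D)=0$ by (T3). Hence $e_w(Y\setminus D)=0$ by \eqref{eq:prefix}, and we conclude by \eqref{eq:lip}.

(b) Consider an arrow $\alpha\to\kappa$ from time $a\ne t$ to time $c$. The fork $v=\max\{a,t\}\wedge c$ is ahead of both $a$ and $t$, and $\alpha$ is marked at $v$ by \eqref{eq:arrow}. By (T2) we have $a<t$, and $a$ determines $\alpha$. By (T4), $\alpha$ determines $\kappa$.
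\end{proof}

\begin{lemma}\label{lem:forget}
If $a<b\le c$, and $Y$ is both $a$-tame and $c$-tame, then $Y\in P_b$.
\end{lemma}

\begin{proof}
By (T1) and (L4), the set $Y$ contains no twin. Conditions (T2), (T3) and (T5) at time $b$ follow from the same conditions at time $a$, and (T4) at time $b$ follows from (T4) at time $c$. So $Y$ is $b$-tame.

A fork ahead of $b$ is ahead of $a$, so no $b$-block is marked, by (T2) at time $a$. The arrows ending in a given $b$-sector start at a single block, by (T5) at time $a$. The time of this block is less than $c$, so by (T4) at time $c$ there is at most one such arrow.

Now apply Lemma~\ref{lem:tame}(a) at time $a$, with $v=a\wedge b$ and $w=b$. By (L1) and (L3), the mean of $e_b(Y)$ over a $b$-block $\kappa$ is at most
\[
\mu(Y\cap D\mid\kappa)\ \le\ \frac1Q\sum_{\alpha\text{ marked at }v}\mu(Y\mid\alpha\cap\kappa)\ \le\ \frac{m\gamma}{Q}+\frac{\#\{\text{arrows ending at }\kappa\}}{Q}.
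\]
Thus $\kappa$ is quiet, and it is clean unless an arrow ends at it. Hence $Y$ is $b$-blank.
\end{proof}

It remains to see that tameness leaves enough freedom to fill most of a carrier.

\begin{lemma}\label{lem:fill}
Let $Y$ be a facet of $P_{t,x}$, with carrier $B=B_t(x,j)$. Then $\mu(Y\mid B)\ge3/4$.
\end{lemma}

\begin{proof}
Let $Y_0=Y\setminus B$, which is a face of $P_t$. The following subsets of $U$ are called \emph{obstacles}:
\begin{compactitem}
\item[(O1)] the windows that meet $Y_0$;
\item[(O2)] the crossings, and the $v$-spots with $v$ ahead of $t$, that involve no $t$-block and in which $Y_0$ has density greater than $\gamma/2$;
\item[(O3)] the $v1$-cells, with $v$ ahead of $t$, on which $\E_{v1}e_v(Y_0)>\beta_{|v|+1}/2$;
\item[(O4)] the blocks that have an arrow to some $t$-block in $Y_0$;
\item[(O5)] the blocks of every $c$-sector, $c>t$, that receives an arrow of $Y$ not starting at $B$.
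\end{compactitem}

\medskip\noindent\textbf{Step 1: If $z\in B$ lies in no obstacle, then $z\in Y$.}
The set $Y^+=Y\cup\{z\}$ has carrier $B$. As $Y$ is a facet, it is enough to show that $Y^+$ is $t$-tame. Condition (T1) holds because the window of $z$ misses $Y_0$.

Consider a crossing, or a $v$-spot with $v$ ahead of $t$, that contains $z$ and involves no $t$-block. By (L2) and (L3), the block $B$ has density $1/Q$ in it. Since it is not an obstacle, $Y^+\subseteq Y_0\cup B$ has density at most $\gamma/2+1/Q\le\gamma$ in it. So when we pass from $Y$ to $Y^+$, only $B$ can acquire a mark at a fork ahead of $t$, and every new arrow starts or ends at $B$.

The $t$-blocks other than $B$ are quiet, hence unmarked, so (T2) holds. If $\alpha\to B$ is a new arrow, then $z\in\alpha$, and by (O4) there is no arrow from $\alpha$ to another $t$-block. So (T4) holds. If $B\to\kappa$ is a new arrow, then $z\in\kappa$, and by (O5) all arrows into the sector of $\kappa$ start at $B$. So (T5) holds.

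For (T3), let $v$ be ahead of $t$, and suppose that no block is marked at $v$ in $Y'\subseteq Y^+$. On the $v1$-cells avoiding $z$ we have $e_{v1}(Y')=e_{v1}(Y'\setminus\{z\})=0$. Let $\Omega$ be the $v1$-cell of $z$. Then $|B\cap\Omega|=|\Omega|/Q$ by (L2), and $Y'$ has density at most $\gamma$ in the spot $B\cap\Omega$. By \eqref{eq:lip}, (O3) and \eqref{eq:const}, on $\Omega$ we have
\[
\E_{v1}e_v(Y')\ \le\ \E_{v1}e_v(Y_0)+\mu(Y'\cap B\mid\Omega)\ \le\ \frac{\beta_{|v|+1}}2+\frac\gamma Q\ \le\ \beta_{|v|+1}.
\]
Hence $e_{v1}(Y')$ vanishes on $\Omega$ as well.

\medskip\noindent\textbf{Step 2: The obstacles cover less than a quarter of $B$.}
The obstacles are parts of certain partitions of $U$: the partition into windows, into crossings of two given times, into $v$-spots of a given time, into $v1$-cells, or into blocks of a given time. By (L2)--(L4), the block $B$ has density $1/Q$ in each part of each partition that occurs. So a union $S$ of parts of one partition satisfies $\mu(S\mid B)=\mu(S)$, and it suffices to add up the measures $\mu(S)$.

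At most $M$ of the $Q$ blocks of time $t$ are unclean in $Y_0$, and all are quiet. Thus $\E e_t(Y_0)\le\tau+M/Q^2=\eta\le\beta_{u+1}$. By \eqref{eq:prefix},
\begin{equation}\label{eq:mass}
\E e_w(Y_0)\ \le\ \sum_{i>|w|}\beta_i\ \le\ 2\beta_{|w|+1}\qquad\text{for every prefix $w$ of $t$.}
\end{equation}
For the empty word, this says that $\mu(Y_0)\le2\eps/Q$. We now go through the five types.

\begin{compactitem}[$\circ$]
\item Windows have $2Q$ points, so (O1) contributes at most $2Q\mu(Y_0)\le4\eps$.
\item At most $2m^2$ partitions occur in (O2). By Markov's inequality, they contribute at most $2m^2\cdot2\mu(Y_0)/\gamma\le4\eps$.
\item In (O3), the fork $v$ contributes at most $2\E e_v(Y_0)/\beta_{|v|+1}$. If $v0$ is a prefix of $t$, this is at most $4\eps$, by \eqref{eq:mass} with $w=v0$. There are at most $u$ such forks.

For any other $v$ ahead of $t$, there is a fork $v'$ such that $v'0$ is a prefix of $t$ and $v'1$ is a prefix of $v$. By Lemma~\ref{lem:tame}(a), $\E e_v(Y_0)\le\mu(Y_0\cap D)$, where $D$ is the union of the at most $m$ blocks marked at $v'$ in $Y_0$. Such a block $\alpha$ has time less than $t$, because $Y_0$ is $t$-blank. By (T4) it has an arrow to at most one $t$-block, so $\mu(Y_0\mid\alpha)\le\gamma+1/Q$. Hence $\E e_v(Y_0)\le m(\gamma+1/Q)/Q\le\eta$. Together, these forks contribute at most $2m\eta/\beta_u\le2\eps$.
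\item In $Y_0$, at most $M$ arrows end at $t$-blocks. So (O4) contributes at most $M/Q\le\eps$.
\item By \eqref{eq:arrow}, no arrow of $Y$ starts at a $t$-block other than $B$. By Lemma~\ref{lem:tame}(b), at most $m$ sectors of each time occur in (O5). They contribute at most $m^2/M=1/32$.
\end{compactitem}
The total is at most $(11+4u)\eps+1/32\le 15/200+1/32<1/4$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prp:reg}}]
We start with (R1). Let $Y\in P_t$ and $x\in\Z_q$. If the sector containing the blocks $B_t(x,\cdot)$ has an unclean block $B_t(y,i)$, then $B_t(x,i+1)$ is a carrier of $Y$. Otherwise every $B_t(x,j)$ is. So $P_t\subseteq P_{t,x}$.

Conversely, suppose that a $t$-tame set $Y$ has carriers $B=B_t(x,j)$ and $B'=B_t(y,i)$ with $x\ne y$. Every $t$-block differs from one of them, and is therefore quiet. Suppose that some sector contains two unclean blocks. Since $Y\setminus B$ and $Y\setminus B'$ are $t$-blank, these two blocks are $B$ and $B'$. But then $i=j-1$ and $j=i-1$, which is impossible in $\Z_4$. So $Y\in P_t$.

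Property (R2) follows from Lemma~\ref{lem:forget}. For (R3), let a twin be a face of $P_{t,x}$. By (T1) it lies in a $t$-block. This block is not quiet, so it is the carrier, and by (L4) the twin determines both $t$ and $x$. Finally, a carrier meets each window in exactly two points, so (R4) follows from Lemma~\ref{lem:fill}.
\end{proof}

\section{The long sweep}\label{sec:sweep}

We first use registers to build a long sweep with a small probe. Then we use the probe to build a long sweep on few points, and finally we pass to normal complexes. Pairs $(t,s)$ are always ordered lexicographically.

\subsection*{Replaying a sweep}

\begin{lemma}\label{lem:replay}
Suppose that there is a $q$-colored sweep of length $L$ on $n$ points with a probe of width $w$, and an $(m,q)$-register on a set $U$. Then there is a $4q$-colored sweep of length $mL$ on at most $n|U|$ points with a probe of width $8w\lceil\log(16w)\rceil$.
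\end{lemma}

\begin{proof}
Let the layers be $K_1,\dots,K_L$, and identify their ground set with $I\times\Z_q$, where $I$ is the set of colors. The new ground set consists of two copies of $U$ for each $i\in I$, with their color classes. It has $2|I||U|\le n|U|$ points. We write its subsets as $Y=(Y_i^+,Y_i^-)_{i\in I}$, with $Y_i^\pm\subseteq U$.

For $t\in[m]$, put $t^+=t$ and $t^-=m+1-t$. Call $Y$ \emph{$t$-admissible} if each $Y_i^\pm$ lies in $P_{t^\pm,x}$ for some $x$. If $Y_i^\pm\notin P_{t^\pm}$, then this $x$ is unique by (R1), and we denote it by $x_i^\pm$. Otherwise $x_i^\pm$ is undefined. Set
\begin{align*}
\out_t(Y)&=\{(i,\,x_i^++x_i^-):\ \text{both $x_i^+$ and $x_i^-$ are defined}\},\\
K'_{t,s}&=\{Y:\ Y\text{ is $t$-admissible and }\out_t(Y)\in K_s\}.
\end{align*}
Admissibility passes to subsets and $\out_t$ is monotone, so $K'_{t,s}$ is a complex. Its faces are rainbow.

To check (S1), let $Y$ lie in $K'_{a,s}$ and in a later layer $K'_{c,s'}$. If $a=c$, apply (S1) to $\out_a(Y)$. If $a<c$, then by (R2) all $Y_i^+$ lie in $P_{b^+}$ for $a<b\le c$, and all $Y_i^-$ lie in $P_{b^-}$ for $a\le b<c$. So for $a\le b\le c$ the set $Y$ is $b$-admissible, and $\out_b(Y)$ is empty. Hence $Y$ lies in all the layers in between.

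Now let $Y$ be a facet of $K'_{t,s}$. We claim that $X=\out_t(Y)$ is a facet of $K_s$. Suppose that a point $(i,x)$ could be added to $X$. As faces are rainbow, the color $i$ does not occur in $X$, so at least one of $x_i^+,x_i^-$ is undefined. We can therefore write $x=y^++y^-$ with $Y_i^\pm\in P_{t^\pm,y^\pm}$. Enlarging $Y_i^+$ and $Y_i^-$ to facets of these two complexes changes $\out_t(Y)$ into $X\cup\{(i,x)\}$, which contradicts the maximality of $Y$. Maximality also shows that $Y_i^\pm$ is a facet of $P_{t^\pm,x_i^\pm}$ for every color $i$ of $X$.

Let $W$ be the union of two independent copies of the given probe, and let $\lambda=\lceil\log(16w)\rceil$. For each color $i$ in $W$, choose $\lambda$ windows independently and uniformly in each of the two copies of $U$ belonging to $i$. The union $W'$ of all chosen windows consists of at most $8w\lambda$ color classes. With probability at least $3/4$, the set $X\cap W$ is private. By (R4), with probability at least $1-4w2^{-\lambda}\ge3/4$, the set $W'$ contains a twin of $Y_i^+$ and a twin of $Y_i^-$ for every color $i$ of $X\cap W$.

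Assume that both events occur; this has probability at least $1/2$. The private set $X\cap W$ is nonempty, so $Y\cap W'$ contains a twin. By (R3), it is not $t'$-admissible for any $t'\ne t$. Moreover $\out_t(Y\cap W')\supseteq X\cap W$, so $Y\cap W'\notin K'_{t,s'}$ for $s'\ne s$. Thus $Y\cap W'$ is private. It follows that $Y$ is private, which is (S2), and that $W'$ is a probe.
\end{proof}

\begin{cor}\label{cor:probe}
For each $u\ge2$, there is a sweep of length at least $2^{u^2}$ on $2^{O(u^3\log u)}$ points with a probe that never has more than $2^{O(u\log u)}$ points.
\end{cor}

\begin{proof}
Let $q$ be the least power of two with $q\ge(200u)^{4u}$. Take a single color class of size $q$, and let the $q$ layers be its single points. This sweep has a probe of width $1$. Apply Lemma~\ref{lem:replay} to it $u$ times, using the $(2^u,4^jq)$-registers of Proposition~\ref{prp:reg} for $j=0,\dots,u-1$.

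The color classes never exceed the size $4^uq=2^{O(u\log u)}$. So each round multiplies the length by $2^u$, and the number of points by at most $2^{O(u^2\log u)}$. If $\lambda_j$ is the logarithm of the width after $j$ rounds, then $\lambda_0=0$ and $\lambda_{j+1}\le\lambda_j+3+\log(\lambda_j+5)$. By induction $\lambda_j=O(j^2)$. Hence each increment is $O(\log u)$, and $\lambda_u=O(u\log u)$.
\end{proof}

\subsection*{Nesting sweeps}

A sweep is \emph{$h$-extendable} if, in every layer, the link of every non-private face has at least $h$ vertices. Note that for $h\ge1$, this condition implies (S2).

\begin{lemma}\label{lem:nest}
Let $G_1,\dots,G_N$ be a sweep on a set $A$ of $h$ points, with a probe that never has more than $\omega$ points. If there is an $h$-extendable sweep of length $L$ on $n$ points, then there is one of length $NL$ on at most $n\,\omega\,(8\ln(2n)+1)$ points.
\end{lemma}

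\begin{proof}
Let $K_1,\dots,K_L$ be the $h$-extendable sweep, on the set $V$, and let $D=\lfloor8\ln(2n)\rfloor+1\ge4$. For $v\in V$ and $j\in[D]$, let $W_{v,j}\subseteq A$ be independent copies of the probe. With positive probability, the following holds.
\begin{quote}
$(\ast)$\quad For every $h$-element set $S\subseteq V$ and every facet $X$ of any $G_t$, at least $h$ pairs $(v,j)\in S\times[D]$ are such that $X\cap W_{v,j}$ is private.
\end{quote}
Indeed, for fixed $S$ and $X$ we have $hD$ independent trials, each succeeding with probability at least $1/2$. By Hoeffding's inequality, fewer than $hD/4$ succeed with probability at most $e^{-hD/8}<(2n)^{-h}$. There are at most $n^h2^h$ pairs $(S,X)$. So we may fix sets $W_{v,j}$ that satisfy $(\ast)$.

The new ground set is $V'=\{(v,j,z):z\in W_{v,j}\}$, which has at most $nD\omega$ points. For $Y\subseteq V'$, let $Y_{v,j}=\{z:(v,j,z)\in Y\}$, and put
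\begin{gather*}
\pi(Y)=\bigcup_{v,j}Y_{v,j},\qquad \out(Y)=\{v\in V:\ Y_{v,j}\text{ is private for some }j\},\\
K'_{t,s}=\{Y:\ \pi(Y)\in G_t\text{ and }\out(Y)\in K_s\}.
\end{gather*}
On the sets $Y$ with $\pi(Y)\in G_t$, the map $\out$ is monotone. So $K'_{t,s}$ is a complex.

Let $Y$ lie in $K'_{a,s}$ and in a later layer $K'_{c,s'}$. If $a=c$, then $\out(Y)$ lies in $K_s,\dots,K_{s'}$. If $a<c$, then $\pi(Y)$ lies in $G_a,\dots,G_c$, so it has no private subset and $\out(Y)$ is empty. In both cases $Y$ lies in all the layers in between, which is (S1). In both cases, too, $\out(Y)$ is not private.

Finally, let $Y$ be a non-private face of $K'_{t,s}$. We have just seen that $\out(Y)$ is not private, so its link in $K_s$ contains a set $S$ of $h$ vertices. Let $X$ be a facet of $G_t$ containing $\pi(Y)$. Take any pair $(v,j)$ provided by $(\ast)$. The set $X\cap W_{v,j}$ is private, but its subset $Y_{v,j}$ is not, because $v\notin\out(Y)$. So there is a point $z\in(X\cap W_{v,j})\setminus Y_{v,j}$. Adding $(v,j,z)$ to $Y$ keeps $\pi(Y)$ inside $X$, and adds at most $v$ to $\out(Y)$. This exhibits $h$ distinct vertices of $\Lk(Y,K'_{t,s})$.
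\end{proof}

\begin{cor}\label{cor:long}
For all large $u$, there is a sweep of length at least $2^{u^4+1}$ on $2^{O(u^3\log u)}$ points.
\end{cor}

\begin{proof}
Let $G$ be the sweep of Corollary~\ref{cor:probe}, and let $h$ be its number of points. Two disjoint simplices with $h$ vertices each form an $h$-extendable sweep of length $2$. Apply Lemma~\ref{lem:nest} to it $u^2$ times, always with the same $G$. Each round multiplies the length by at least $2^{u^2}$. As long as there are at most $2^{u^4}$ points, each round multiplies their number by at most $2^{O(u\log u)}$. By induction their number stays within $2h\cdot2^{u^2\cdot O(u\log u)}=2^{O(u^3\log u)}$, which is indeed less than $2^{u^4}$ for large $u$.
\end{proof}

\subsection*{From sweeps to normal complexes}

The layers built so far need not be pure, and their links need not be connected. The next two lemmas repair both defects, for an arbitrary sweep, at polynomial cost.

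\begin{lemma}\label{lem:pure}
If there is a sweep of length $L$ on $n$ points, then there is one of length $L$ on at most $4n^5$ points whose layers are all pure of the same rank $p\le2n^2$.
\end{lemma}

\begin{proof}
Let $K_1,\dots,K_L$ be the sweep, on the set $V$. Each layer has a private face, so $L\le2^n$. Let $p$ be the power of two with $n^2<p\le2n^2$. Let $T_1,\dots,T_L\subseteq\F_p^2$ be the graphs of $L$ distinct polynomials of degree at most $n$. Each has $p$ points, and any two share at most $n$.

For $Y\subseteq V\times\F_p^2$, let $Y_v$ be the fiber of $Y$ over $v$, and let $\supp Y=\{v:Y_v\ne\varnothing\}$. Let $K'_t$ consist of the sets $Y$ with $|Y|\le p$ for which some $v\in V$ satisfies
\[
\supp Y\cup\{v\}\in K_t,\qquad Y_v\subseteq T_t,\qquad |Y_{v'}|\le n\ \text{ for all }v'\ne v.
\]
This is a complex. It is pure of rank $p$, since we can enlarge $Y_v$ inside $T_t$ until $|Y|=p$.

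Let $Y\in K'_a\cap K'_c$ with $a<c$. A fiber with more than $n$ points would lie in $T_a\cap T_c$, so there is none. Hence $|Y|\le n^2<p$, which proves (S2). For $a\le b\le c$, the set $\supp Y$ is a non-private face of $K_b$, so some point $v\notin\supp Y$ can be added to it in $K_b$. This $v$ shows that $Y\in K'_b$, which proves (S1).
\end{proof}

We use three standard facts from topology, see \cite{Bj}. A join of complexes, at least $r$ of which have a vertex, is $(r-2)$-connected. If two complexes and their intersection are $k$-connected, so is their union. The $e$-skeleton of a $k$-connected complex is $\min\{e-1,k\}$-connected. For Theorem~\ref{thm:main} itself, only ordinary connectivity is needed.

\begin{lemma}\label{lem:normal}
Let $r\ge2$. If there is a sweep of length $L$ on $n$ points, then there is a pure complex $C$ with at most $12rn^7$ vertices and $\diam(C)\ge L-2$, in which every link of dimension $e\ge0$ is $\min\{e-1,r-2\}$-connected. In particular, $C$ is normal and satisfies $(S_r)$ over every field.
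\end{lemma}

\begin{proof}
Let $K_1,\dots,K_L$ be the sweep of rank $p$ given by Lemma~\ref{lem:pure}, and let $k=rp+2$. Write $K^{\ast k}$ for the join of $k$ disjoint copies of a complex $K$. A face of it is a $k$-tuple of faces of $K$, its \emph{components}. Put
\[
J_t=(K_t\cup K_{t+1})^{\ast k}\quad(1\le t<L),\qquad J=J_1\cup\dots\cup J_{L-1},\qquad C=\{\sigma\in J:\ |\sigma|\le kp-rp\}.
\]
The $J_t$ are pure of rank $kp$, so $C$ is pure of rank $kp-rp$. It has at most $4kn^5\le12rn^7$ vertices. By (S1), the indices $t$ for which $J_t$ contains a given set form an interval, and $J_t\cap J_{t+1}=K_{t+1}^{\ast k}$.

Let $\sigma\in C$. At least $r$ components of $\sigma$ have fewer than $p$ elements. So the link of $\sigma$ in any $J_t$ or $K_t^{\ast k}$ containing it is a join in which at least $r$ factors have a vertex, and is $(r-2)$-connected. Let $J_a,\dots,J_c$ be the complexes $J_t$ that contain $\sigma$. For $a\le t<c$, the interval property gives
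\[
\big(\Lk(\sigma,J_a)\cup\dots\cup\Lk(\sigma,J_t)\big)\cap\Lk(\sigma,J_{t+1})\ =\ \Lk(\sigma,K_{t+1}^{\ast k}).
\]
By induction on $t$, the complex $\Lk(\sigma,J)$ is $(r-2)$-connected. Since $\Lk(\sigma,C)$ is a skeleton of it, the claim on links follows.

A face of $J$ with at least $kp-rp-1=kp-(k-1)$ elements has a component with $p$ elements. That component is private, say to $K_s$, and so the face can lie in $J_t$ only for $t\in\{s-1,s\}$. We apply this to the intersection of two adjacent facets of $C$: if they lie in $J_t$ and $J_{t'}$, then $|t-t'|\le1$. It also shows that a facet of $C$ in $K_1^{\ast k}$ lies only in $J_1$, and that one in $K_L^{\ast k}$ lies only in $J_{L-1}$. Two such facets are at distance at least $L-2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:serre}}]
By Corollary~\ref{cor:long} and Lemma~\ref{lem:normal}, there is an absolute constant $c_0\ge1$ with the following property. For all large $u$ and all $r\ge2$, some normal complex with at most $r\,2^{c_0u^3\log u}$ vertices satisfies $(S_r)$ over every field and has diameter at least $2^{u^4}$.

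Fix $0<\delta<1$; for Theorem~\ref{thm:main}, take $\delta=1/2$. For large $n$, set
\[
r=\lfloor n^{1-\delta}\rfloor,\qquad u=\Big\lfloor\Big(\frac{\delta\log n}{c_0\log\log n}\Big)^{1/3}\Big\rfloor .
\]
Then $c_0u^3\log u\le\delta\log n$, so the complex has at most $n$ vertices. Taking cones raises their number to exactly $n$, and preserves normality, the condition $(S_r)$ and the facet-ridge graph. Finally, $u^4\ge c\,(\log n/\log\log n)^{4/3}$ for a constant $c>0$ that depends only on $\delta$.
\end{proof}

{\small
\begin{thebibliography}{EHRR10}
\itemsep=0pt

\bibitem[AB14]{AB} K.~A. Adiprasito and B.~Benedetti, \emph{The Hirsch conjecture holds for normal flag complexes}, Math. Oper. Res. \textbf{39} (2014), 1340--1348.

\bibitem[BM26]{BM} B.~Benedetti and G.~Menara, \emph{Diameter bounds for complexes that are close to flag or close to normal}, arXiv:2611.08071 (2026).

\bibitem[BS80]{BS} J.~L. Bentley and J.~B. Saxe, \emph{Decomposable searching problems I: Static-to-dynamic transformation}, J. Algorithms \textbf{1} (1980), 301--358.

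\bibitem[Bj\"o95]{Bj} A.~Bj\"orner, \emph{Topological methods}, in Handbook of Combinatorics, Elsevier, 1995, 1819--1872.

\bibitem[CW26]{CW} Y.~Chen and A.~Wiebe, \emph{Non-realizability of 4091 topological prismatoids}, arXiv:2611.38348 (2026).

\bibitem[EHRR10]{EHRR} F.~Eisenbrand, N.~H\"ahnle, A.~Razborov and T.~Rothvo\ss, \emph{Diameter of polyhedra: limits of abstraction}, Math. Oper. Res. \textbf{35} (2010), 786--794.

\bibitem[Hol16]{Holmes} B.~Holmes, \emph{On the diameter of dual graphs of Stanley--Reisner rings with Serre $(S_2)$ property and Hirsch type bounds on abstractions of polytopes}, arXiv:1611.07354 (2016).

\bibitem[Kal10]{Polymath} G.~Kalai et al., \emph{Polymath 3: Polynomial Hirsch conjecture}, discussion at \texttt{gilkalai.wordpress.com}, 2010.

\bibitem[KK92]{KK} G.~Kalai and D.~J. Kleitman, \emph{A quasi-polynomial bound for the diameter of graphs of polyhedra}, Bull. Amer. Math. Soc. \textbf{26} (1992), 315--316.

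\bibitem[KT00]{KT} J.~Katz and L.~Trevisan, \emph{On the efficiency of local decoding procedures for error-correcting codes}, Proc. 32nd ACM STOC (2000), 80--86.

\bibitem[KW67]{KW} V.~Klee and D.~W. Walkup, \emph{The $d$-step conjecture for polyhedra of dimension $d<6$}, Acta Math. \textbf{117} (1967), 53--78.

\bibitem[Lar70]{Lar} D.~G. Larman, \emph{Paths on polytopes}, Proc. London Math. Soc. (3) \textbf{20} (1970), 161--178.

\bibitem[LGY26]{LGY} T.~Liu, D.~Ge and Y.~Ye, \emph{A curved-path refinement of the Kalai--Kleitman diameter bound}, arXiv:2609.33434 (2026).

\bibitem[MT09]{MT} S.~Murai and N.~Terai, \emph{$h$-vectors of simplicial complexes with Serre's conditions}, Math. Res. Lett. \textbf{16} (2009), 1015--1028.

\bibitem[NW94]{NW} N.~Nisan and A.~Wigderson, \emph{Hardness vs randomness}, J. Comput. System Sci. \textbf{49} (1994), 149--167.

\bibitem[Ope26]{OAI} OpenAI, announcement of polytopes with superpolynomial diameter, 2026; cited after \cite{CW}.

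\bibitem[San12]{San12} F.~Santos, \emph{A counterexample to the Hirsch conjecture}, Ann. of Math. (2) \textbf{176} (2012), 383--412.

\bibitem[San13]{San13} F.~Santos, \emph{Recent progress on the combinatorial diameter of polytopes and simplicial complexes}, TOP \textbf{21} (2013), 426--460.

\bibitem[Sha79]{Shamir} A.~Shamir, \emph{How to share a secret}, Comm. ACM \textbf{22} (1979), 612--613.

\bibitem[Suk19]{Suk} N.~Sukegawa, \emph{An asymptotically improved upper bound on the diameter of polyhedra}, Discrete Comput. Geom. \textbf{62} (2019), 690--699.

\bibitem[Tod14]{Todd} M.~J. Todd, \emph{An improved Kalai--Kleitman bound for the diameter of a polyhedron}, SIAM J. Discrete Math. \textbf{28} (2014), 1944--1947.

\end{thebibliography}
}

\end{document}
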